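\documentclass[12pt,draftclsnofoot,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\Csum}{C_{\mathrm{sum}}}
\newcommand{\Chlp}{C_{\mathrm{hlp}}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}

\title{The Capacity Region of the $K$-User MAC Wiretap Channel with Confidential and Open Messages Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the $K$-user discrete memoryless (DM) multiple access wiretap (MAC-WT) channel with secret and open messages under strong secrecy. Xu, Wong, and Caire gave an achievable region for this channel and left a matching converse open. Applying their region to blocks of $n$ symbols with prefix channels gives a family of regions whose union is dense in the capacity region. We show that this limit cannot be avoided. On explicit two-user channels, $n=2$ exceeds the best known single-letter sum secrecy rate by an arbitrarily large amount. Our main result is that, for every $K\ge2$ and every constant $\Delta$, no algorithm approximates the sum secrecy capacity to within $\Delta$ bits, and no computable converse is tight to within $\Delta$ bits. The capacity region therefore has no single-letter or finite-letter characterization with computable cardinality bounds. This holds already without open messages, and for one sender with one helper. The proof combines the undecidability theorem behind the refutation of the Aldous--Lyons conjecture with the entropic polynomial Freiman--Ruzsa theorem.
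\end{abstract}

\begin{IEEEkeywords}
Multiple access wiretap channel, strong secrecy, secret and open messages, capacity region, uncomputability.
\end{IEEEkeywords}

\section{Introduction}

With one transmitter, the secrecy capacity of a DM wiretap channel has a single-letter formula \cite{wyner,ck}. With several independent transmitters, only bounds are known in general. Achievable regions for the MAC-WT channel were derived in \cite{tekin} and, under strong secrecy, in \cite{yassaee,hayashi}. The case of one sender and one helper was studied in \cite{tang}. Open messages, which the legitimate receiver (Bob) must decode but which need not be hidden from the eavesdropper (Eve), were considered in \cite{tekin,xu22}. The closest work is that of Xu, Wong, and Caire \cite{xwc}. Their region contains those of \cite{yassaee,hayashi,xu22}, and they point out that a tight converse is unknown even for two users without open messages.

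Two kinds of negative results are known for other models. First, particular single-letter regions are suboptimal, including those of Han and Kobayashi \cite{nair} and of Marton \cite{huang}. Such results leave room for a better formula. Second, exact questions about network coding and entropic matroids are undecidable \cite{li,kuhne}, and capacity is uncomputable for channels with memory \cite{elkouss} and in a restricted zero-error quantum setting \cite{bmz}. We know of no earlier proof that the vanishing-error capacity of a finite classical memoryless channel cannot be approximated.

This paper enlarges the region of \cite{xwc} and answers the converse question in the negative. The contributions are as follows.

\begin{itemize}
\item \emph{Larger achievable regions:} Block versions of the region in \cite{xwc} exhaust the capacity region (Theorem~\ref{th:cap}). This step is a standard regularization. The gain is unbounded already at block length two, even against the single-letter region with arbitrary prefix channels and time sharing (Theorem~\ref{th:ex}).

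\item \emph{No computable converse:} For $K\ge2$, the sum secrecy capacity cannot be approximated to within any constant (Theorem~\ref{th:main}). Every computable achievable region therefore falls short by an unbounded amount. By \cite{ck}, the condition $K\ge2$ cannot be dropped.

\item \emph{Proof techniques:} We build channels on which nearly optimal inputs must repeat their bits according to permutations of the coordinates, and on which the rate measures how well these permutations satisfy a given local test. We rely on two deep results: the undecidability of such tests \cite{bclv,bcv}, which builds on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{mip}, and the polynomial Freiman--Ruzsa theorem \cite{ggmt}. We also borrow the aligned image argument of \cite{davoodi}, Shearer's inequality \cite{shearer}, and the idea of conditioning on a few random coordinates \cite{montanari,rt}. Aligning structured noise at one receiver is familiar from \cite{he}.
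\end{itemize}

Section~\ref{s:model} defines the problem and Section~\ref{s:main} states the results. Section~\ref{s:proof} proves uncomputability, Section~\ref{s:ex} treats the explicit example, and Section~\ref{s:con} concludes. The remaining proofs are in the appendices.

\textbf{Notations:} Logarithms are to base $2$, $[n]=\{1,\dots,n\}$, and $[x]^+=\max(x,0)$. We write $X_{\cS}=(X_k)_{k\in\cS}$ and $R_{\cS}=\sum_{k\in\cS}R_k$. For a subspace $\cU$, the coset containing $U$ is $U\bmod\cU$.

\section{Channel Model and Problem Definition}\label{s:model}

Let $\cK=[K]$, and let $P_{Y,Z|X_{\cK}}$ be a memoryless channel with finite alphabets. Bob observes $Y^n$ and Eve observes $Z^n$. User $k$ has a secret message $M_k^{\rm s}$ and an open message $M_k^{\rm o}$, of rates $R_k^{\rm s}$ and $R_k^{\rm o}$. All messages are independent and uniform. Each encoder may use private randomness.

\begin{definition}
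A rate tuple is achievable if there is a sequence of codes for which Bob decodes all messages with vanishing error probability and $I(M_{\cK}^{\rm s};Z^n)\to0$. The capacity region $\mathscr C$ is the closure of the set of achievable tuples. The maxima of $R_{\cK}^{\rm s}$ and of $R_1^{\rm s}$ over $\mathscr C$ are denoted by $\Csum$ and $\Chlp$.
\end{definition}

Thus $\Chlp$ is the secrecy capacity of user $1$ when the others act as helpers.

Fix independent inputs and a set $\cK'\subseteq\cK$. By \cite[Theorem~3]{xwc}, a nonnegative tuple belongs to $\mathscr C$ if $R_k^{\rm s}=0$ for $k\notin\cK'$ and
\begin{equation}\label{xwc}
R_{\cS}^{\rm s}+R_{\cS\setminus\cS'}^{\rm o}+R_{\mathcal T}^{\rm o}\le
\big[I(X_{\cS\cup\mathcal T};Y|X_{\cK\setminus(\cS\cup\mathcal T)})-I(X_{\cS'};Z|X_{\cK\setminus\cK'})\big]^+
\end{equation}
for all $\cS'\subseteq\cS\subseteq\cK'$ and $\mathcal T\subseteq\cK\setminus\cK'$. By \cite[Theorem~4]{xwc}, the largest sum secrecy rate among these tuples, over all $\cK'$, is
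\begin{equation}\label{xwcsum}
\max_{\cK'}\big[I(X_{\cK'};Y|X_{\cK\setminus\cK'})-I(X_{\cK'};Z|X_{\cK\setminus\cK'})\big]^+ .
\end{equation}

Now let $(V_k,X_k^n)$, $k\in\cK$, be independent pairs, with $V_k$ finite-valued. Apply (\ref{xwc}) to the channel from $V_{\cK}$ to $(Y^n,Z^n)$ and divide the rates by $n$. Let $\mathscr R_n$ be the closed convex hull of all tuples obtained in this way. Then $\mathscr R_1$ contains the region of \cite{xwc}. Maximizing over the same pairs, define
\begin{equation}\label{Cn}
C_n=\frac1n\max\big[I(V_{\cK};Y^n)-I(V_{\cK};Z^n)\big].
\end{equation}

\begin{definition}
A \emph{computable converse} for $\Csum$ is an algorithm that, given a channel with rational transition probabilities, prints a sequence of rational upper bounds on $\Csum$. It is \emph{$\Delta$-tight} if, for every such channel, the infimum of the sequence is at most $\Csum+\Delta$. The same terms apply to $\Chlp$.
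\end{definition}

\section{Main Results}\label{s:main}

\subsection{Auxiliary Results}

We first state the two external theorems. Let $F(\Gamma)$ be the free group on $\Gamma$.

\begin{fact}[\cite{bclv,bcv}]\label{f:al}
An algorithm maps each Turing machine $\mathsf M$ to a finite set $\Gamma$, a finite set $\mathcal W\subset F(\Gamma)$, and a family $\mathcal A$ of subsets of $\mathcal W$, with the following properties. Call a point $x$ of an $F(\Gamma)$-action \emph{good} if $\{w\in\mathcal W:xw=x\}\in\mathcal A$.
\begin{enumerate}
\item If $\mathsf M$ halts, some action on a nonempty finite set has only good points.
\item Otherwise, there is $\delta>0$ such that in every action on a nonempty finite set, at least a fraction $\delta$ of the points are not good.
\end{enumerate}
\end{fact}

In the language of \cite{bclv}, the main theorem of \cite{bcv} and the reduction in \cite{bclv} produce a subgroup test that has a perfect finitely described strategy if $\mathsf M$ halts, and has sofic value below $1$ otherwise. Here $\mathcal W$ collects the words in its challenges, and $\mathcal A$ consists of the subsets that pass every challenge of positive probability.

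For independent variables in $\F_2^N$, put $d[U;U']=H(U+U')-\frac12H(U)-\frac12H(U')$, which is nonnegative.

\begin{fact}[\cite{ggmt}]\label{f:pfr}
For independent $U_1,U_2\in\F_2^N$, there is a subspace $\cU$ such that an independent uniform $U^\circ\in\cU$ satisfies $d[U_1;U^\circ]+d[U_2;U^\circ]\le11\,d[U_1;U_2]$.
\end{fact}

The first lemma turns a difference of entropies into a secrecy capacity. Let $\mathsf T=P_{D,E|T_1,T_2}$ be any finite memoryless channel, and define
\[
\Theta_n(\mathsf T)=\max\big[H(E^n)-H(D^n)\big],\qquad \Theta(\mathsf T)=\sup_n\Theta_n(\mathsf T)/n,
\]
where the maximum is over independent $T_1^n,T_2^n$. Since $\Theta_n$ is superadditive, the $k$-fold product channel satisfies $\Theta(\mathsf T^k)=k\,\Theta(\mathsf T)$.

Identify the alphabets of $D$ and $E$ with subsets of a finite field $\F$. Let $G,G'$ be independent uniform elements of $\F\setminus\{0\}$, drawn afresh at each channel use. The two-user MAC-WT channel \emph{associated with} $\mathsf T$ has inputs $X_1=(T_1,W,W')$, with $W,W'\in\F$, and $X_2=T_2$. Its outputs are
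\begin{equation}\label{assoc}
Y=(W+GD,\;W',\;G),\qquad Z=(W'+G'E,\;G').
\end{equation}

\begin{lemma}\label{l:embed}
For the channel (\ref{assoc}) and every $n$, the region $\mathscr R_n$ contains a tuple with $R_1^{\rm s}=\log|\F|+\Theta_n/n$, and $C_n\le\log|\F|+\Theta_n/n+2$.
\end{lemma}
\noindent\textbf{Proof:} See Appendix~\ref{a:embed}. \hfill$\Box$

\begin{lemma}\label{l:tie}
Let $U_j=(a_j,b_j)$, $j=1,2$, be independent binary vectors of the same shape, and let $U_+=U_1+U_2$. Then
\[
H(a_1)+H(b_2)-H(U_+)\le I(a_1;b_1|U_+).
\]
\end{lemma}
\noindent\textbf{Proof:} The left side equals $H(U_1|U_+)-H(b_1|a_1)-H(a_2|b_2)$. Moreover, $H(b_1|a_1)\ge H(b_1|a_1,U_+)$ and $H(a_2|b_2)\ge H(a_2|b_2,U_+)=H(a_1|b_1,U_+)$. \hfill$\Box$

Next, let $\mathcal H$ be the polytope of monotone submodular functions $h$ on subsets of five symbols $\{u,v,u',v',s\}$ such that $h(\emptyset)=0$, each singleton has value at most $1$, and
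\[
h(u'v')=h(u's)=h(v's)=h(u'v's).
\]
Let $h^*\in\mathcal H$ be the entropy function of two independent uniform bits $u,v$, together with $u'=u$, $v'=v$, and $s=u+v$. Consider the seven \emph{rules}
\begin{equation}\label{rules}
(u,2\theta),\ (u',2\theta),\ (v,\theta),\ (v',\theta),\ (s,\theta^3),\ (u,\theta^3),\ (v,\theta^3).
\end{equation}
Form a random set $\Lambda$ by letting each rule $(x,p)$ independently insert $x$ with probability $p$. Put
\[
L(h)=h(uv)+h(u'v')-h(uvu'v')-\Ex\,h(\Lambda).
\]

\begin{lemma}\label{l:lp}
For all sufficiently small $\theta>0$, the function $h^*$ is the unique maximizer of $L$ on $\mathcal H$.
\end{lemma}
\noindent\textbf{Proof:} See Appendix~\ref{a:lp}. \hfill$\Box$

We fix one such rational $\theta<1/2$ for the rest of the paper.

\begin{lemma}\label{l:perm}
For each $p\in(0,1)$ there is a constant $c_p$ with the following property. Let $\varepsilon>0$, and let $u=(u_i)_{i\in[N]}$ and $u'=(u_i')_{i\in[N]}$ be lists of vectors over $\F_2$. Let $\mathcal I,\mathcal I'$ contain each index independently with probability $p$. Suppose that $\rk u$ and $\rk u'$ are at least $(1-\varepsilon)N$, that $\rk(u,u')\le(1+\varepsilon)N$, and that
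\[
\Ex\rk(u_{\mathcal I},u'_{\mathcal I'})\le(2p-p^2+\varepsilon)N .
\]
Then some permutation $\pi$ satisfies $\rk(u_{\pi(i)}+u_i')_{i\in[N]}\le c_p\,\varepsilon^{1/3}N$.
\end{lemma}
\noindent\textbf{Proof:} See Appendix~\ref{a:perm}. \hfill$\Box$

\subsection{Achievable Regions and the Converse Problem}

\begin{theorem}\label{th:cap}
The capacity region $\mathscr C$ is the closure of $\bigcup_n\mathscr R_n$. The largest sum secrecy rate in $\mathscr R_n$ is $C_n$, which is computable to any precision. In particular, $\Csum=\sup_nC_n$.
\end{theorem}
\noindent\textbf{Proof:} See Appendix~\ref{a:cap}. \hfill$\Box$

\begin{theorem}\label{th:ex}
For every positive integer $k$, there is an explicit two-user channel for which $\mathscr R_2$ contains a tuple with $R_1^{\rm s}\ge C_1+k/4-2$.
\end{theorem}
\noindent\textbf{Proof:} See Section~\ref{s:ex}. \hfill$\Box$

Note that $C_1$ dominates every rate $I(V_{\cK};Y|Q)-I(V_{\cK};Z|Q)$ with the users independent given $Q$. Adding prefix channels and time sharing to \cite{yassaee,hayashi,xu22,xwc} therefore does not close this gap.

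\begin{theorem}\label{th:main}
Let $K\ge2$ and $\Delta\ge0$. Neither $\Csum$ nor $\Chlp$ has a $\Delta$-tight computable converse. In particular, no algorithm approximates either quantity to within $\Delta$ bits for all $K$-user DM MAC-WT channels with rational transition probabilities.
\end{theorem}
\noindent\textbf{Proof:} See Section~\ref{s:proof}. \hfill$\Box$

\begin{corollary}
Consider any inner bound on $\mathscr C$ whose largest sum secrecy rate is computable from the channel. For every $\Delta$, there is a two-user channel on which some $\mathscr R_n$ exceeds that rate by more than $\Delta$ bits. This applies to $\mathscr R_{n_0}$ whenever $n_0$ is a computable function of the channel.
\end{corollary}
\noindent\textbf{Proof:} Otherwise, adding $\Delta$ to that rate and approximating from above gives a $\Delta$-tight computable converse. \hfill$\Box$

\begin{remark}
A conventional single-letter formula maximizes finitely many information expressions over distributions on alphabets of computably bounded size, subject to factorization constraints. Its value can be approximated by a grid search, so Theorem~\ref{th:main} excludes every such formula. The cardinality bounds matter, since quantified formulas over unbounded alphabets can describe very general capacity regions \cite{lifo}. \hfill$\lozenge$
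\end{remark}

\section{Uncomputability Proof}\label{s:proof}

Fix a machine $\mathsf M$ and the data $(\Gamma,\mathcal W,\mathcal A)$ of Fact~\ref{f:al}. Constants in $O(\cdot)$ may depend on these data. We first restate the test as a quadratic minimization over permutations, and then realize that minimization by a channel.

\subsection{Layouts and Their Energy}

Choose a finite set $\mathcal B\subset F(\Gamma)$ that contains $1$, $\mathcal W$, and $\Gamma\cup\Gamma^{-1}$, and is closed under taking prefixes. Call the elements of $\mathcal G=\mathcal B\times[4]$ \emph{generators}. For all $w,w',ww'\in\mathcal B$ and distinct $i,j,k\in[4]$, form a \emph{triangle} with corners $0,1,2$ and directed edges
\[
0\xrightarrow{(w,i)}1,\qquad 1\xrightarrow{(w',j)}2,\qquad 0\xrightarrow{(ww',k)}2 .
\]
The three generators of a triangle are distinct, and each generator occurs in at least three triangles. A \emph{label} is one end of one edge of one triangle. It has a generator, a corner, and a direction (tail or head). Let $\mathcal L$ be the set of labels, and let $m=|\mathcal L|$.

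Take $2|\mathcal G|+1$ colors. A \emph{vertex type} consists of a color $c$ and, for each generator $g$, the color of an out-neighbor and the color of an in-neighbor along $g$. We impose two conditions.
\begin{enumerate}
\item One of the two neighbor colors for $g$ equals $c$ only if both do. In that case we call $g$ a \emph{loop}.
\item The set $\{w\in\mathcal W:(w,1)\text{ is a loop}\}$ belongs to $\mathcal A$.
\end{enumerate}
If no vertex type exists, then $\mathsf M$ does not halt, so assume that one does. An \emph{edge type} assigns an ordered pair of colors to each generator. A \emph{type} $t$ consists of a vertex type and an edge type.

Either kind of type gives each label $\ell$ a pair $\chi(\ell)=(\text{tail color},\text{head color})$. For a vertex type, the end $\ell$ has color $c$ and the other end has the corresponding neighbor color. For an edge type, $\chi(\ell)$ is the pair assigned to the generator of $\ell$.

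Define three weights on unordered pairs $\{\ell,\ell'\}$ of distinct labels.
\begin{itemize}
\item $f_{23}$ is nonzero exactly when $\ell,\ell'$ are the two ends of one edge of a triangle.
\item $f_{13}$ is nonzero exactly when $\ell,\ell'$ lie at the same corner of one triangle.
\item $f_{12}$ depends on a vertex or edge type. It is nonzero exactly when $\ell,\ell'$ have the same generator, lie in different triangles, and either have the same direction or have equal colors in $\chi(\ell)$. In these cases $\chi(\ell)=\chi(\ell')$.
\end{itemize}
The three supports are disjoint. Choose the nonzero values to be positive integers, at most some $\nu$, such that a value determines the pair $\{\ell,\ell'\}$ and, for $f_{12}$, also $\chi(\ell)$.

Put $\Omega=[n]\times\mathcal L$ and $N=mn$. A \emph{layout} $\beta$ of order $n$ consists of types $t_1,\dots,t_n$ and two permutations $\beta_1,\beta_2$ of $\Omega$. Let $\beta_3$ be the identity. If $\beta_j(\omega)=(i,\ell)$, we say that on \emph{side} $j$ the element $\omega$ has \emph{cell} $i$ and label $\ell$. Cells on sides $1$, $2$, and $3$ will represent vertices, edges, and triangles.

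For $j\in\{k,l\}$, define $f_{kl}^{(j)}$ on unordered pairs in $\Omega$ as follows. It is zero if the two elements lie in different cells on side $j$. Otherwise it is $f_{kl}$ of their labels on that side. For $f_{12}$, use the vertex type of the cell on side $1$ and the edge type of the cell on side $2$. Set
\[
\kappa_1=f_{12}^{(1)}+f_{13}^{(1)},\qquad\kappa_2=f_{23}^{(2)},\qquad\mu=4\nu^2+3 .
\]
With inner products taken over unordered pairs, the \emph{energy} of the layout is
\begin{align}\label{energy}
\cE(\beta)={}&\|\kappa_1\|^2+\|f_{12}^{(2)}\|^2+\|f_{13}^{(3)}\|^2+\mu\|\kappa_2\|^2+\mu\|f_{23}^{(3)}\|^2\nonumber\\
&-2\langle\kappa_1,f_{12}^{(2)}+f_{13}^{(3)}\rangle-2\mu\langle\kappa_2,f_{23}^{(3)}\rangle .
\end{align}
The first line equals $\sum_iq(t_i)$ for an integer-valued function $q$ of the type.

\begin{lemma}\label{l:layout}
If $\mathsf M$ halts, some layout has energy $0$. Otherwise, there is $\delta'>0$ such that every layout of order $n$ has energy at least $\delta'n$.
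\end{lemma}
\noindent\textbf{Proof:} See Appendix~\ref{a:layout}. \hfill$\Box$

\subsection{Channel Construction}

We define a channel $\mathsf T_\eta$ for each sufficiently small rational $\eta>0$. Its inputs are $T_1=(t,U_1)$ and $T_2=U_2$, where $t$ is a type and $U_j=(a_j,b_j)\in\F_2^{2m}\times\F_2^{2m}$. Write $a_1=(u,v)$, $b_1=(u',v')$, and $s=u'+v'$, with each of these five vectors indexed by $\mathcal L$. With $U_+=U_1+U_2$, the outputs are
\[
E=(t,a_1,b_2),\qquad D=(t,U_+,S,O_1,O_2).
\]
Here $S=(S_1,S_2)$ is a pair of independent uniform seeds, independent of the inputs. Together with $t$, the seed $S_j$ determines the coins used for the observation $O_j$.

\subsubsection{The observation $O_1$}
Each rule $(x,p)$ in (\ref{rules}) reveals each bit $x_\ell$ with probability $p$. All coins are independent, with two exceptions. The coins within the rule $(u,\theta^3)$ have pairwise covariances $\lambda(f_{12}+f_{13})$, computed from the vertex type. The coins within the rule $(v,\theta^3)$ have pairwise covariances $\lambda f_{23}$.

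To obtain covariances $\lambda f$ for coins $\xi_\ell$ of bias $p$, multiply their product distribution by
\[
1+\frac{\lambda}{p^2(1-p)^2}\sum_{\{\ell,\ell'\}}f(\ell,\ell')(\xi_\ell-p)(\xi_{\ell'}-p).
\]
Fix a rational $\lambda>0$ small enough that these factors are positive.

\subsubsection{The observation $O_2$}
For each pair $\{\ell,\ell'\}$ there are three \emph{probes}:
\begin{center}
\begin{tabular}{c|c|c|c}
Kind & Value & Weight & Side\\\hline
1 & $(v'_\ell,\ v'_{\ell'},\ u'_\ell+u'_{\ell'})$ & $f_{13}/\gamma_1$ & 3\\
2 & $(u'_\ell,\ u'_{\ell'},\ v'_\ell+v'_{\ell'})$ & $\mu f_{23}/\gamma_2$ & 3\\
3 & $v_\ell+v_{\ell'}$ & $f_{12}/\gamma_3$ & 2
\end{tabular}
\end{center}
The last weight uses the edge type, and
\[
\gamma_1=(1-2\theta)^4(1-\theta^3)^2,\quad\gamma_2=(1-\theta)^4(1-\theta^3)^2,\quad\gamma_3=\theta^6(1-2\theta)^4\gamma_2 .
\]
Discard probes of weight zero. A probe $e$ of weight $w_e$ is revealed independently with probability $\eta w_e$. In addition, $O_2$ contains a fresh uniform bit with probability $\eta c(t)$, where $c(t)\ge0$ is chosen below. We require $\eta$ to be small enough that all these probabilities are at most $1$.

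From now on, the letters $U_j,a_j,b_j,u,v,\dots,O_j,S_j$ denote whole blocks of $n$ channel uses. Thus $u,v,u',v',s$ are indexed by $\Omega$. For a fixed type sequence and independent $U_1,U_2$, put
\[
\Phi_0=H(a_1)+H(b_2)-H(U_+),\qquad\Phi=\Phi_0-H(O_1,O_2|U_+,S).
\]
Both outputs contain the type sequence, so its entropy cancels in $H(E^n)-H(D^n)$. Conditioning on it keeps the users independent. Hence
\begin{equation}\label{ThetaPhi}
\Theta(\mathsf T_\eta)=\sup\Phi/n-\sigma_\eta ,
\end{equation}
where $\sigma_\eta$ is the entropy of one seed pair. The supremum is over $n$, type sequences, and independent $U_1,U_2$.

\subsection{The Cost of a Layout}

A layout $\beta$ defines the $2N$-dimensional subspace
\[
\cU_\beta=\{(u,v,u',v'):u_{\beta_1(\omega)}=u'_\omega,\ v_{\beta_2(\omega)}=v'_\omega\text{ for all }\omega\in\Omega\}.
\]
Write $H_\beta$ for entropy when $U_1$ is uniform on $\cU_\beta$. The \emph{components} $(u'_\omega,v'_\omega)$ are then independent. Each component has seven mutually independent coins, one for each rule, and every bit of $O_1$ concerns a single component. Therefore
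\begin{equation}\label{ideal1}
H_\beta(O_1|S_1)=N\,\Ex\,h^*(\Lambda).
\end{equation}

Let $\xi^u_\omega$ indicate that some rule reveals $u'_\omega$ or its copy in $u$. Define $\xi^v_\omega$ and $\xi^s_\omega$ in the same way. These three families of indicators are independent. For $\omega\ne\omega'$,
\[
\operatorname{Cov}(\xi^u_\omega,\xi^u_{\omega'})=(1-2\theta)^4\lambda\kappa_1(\omega,\omega'),\qquad
\operatorname{Cov}(\xi^v_\omega,\xi^v_{\omega'})=(1-\theta)^4\lambda\kappa_2(\omega,\omega').
\]
Each probe concerns two components $\omega,\omega'$. A sum of bits from two components is determined exactly when both bits are.

For kind 1, the two $v'$ bits contribute a constant to the conditional entropy. Given $v'_\omega$, the bit $u'_\omega$ is unknown exactly when $(1-\xi^u_\omega)(1-\xi^s_\omega)=1$. The covariance of these indicators for $\omega$ and $\omega'$ is $\gamma_1\lambda\kappa_1$. Kind 2 is symmetric, with covariance $\gamma_2\lambda\kappa_2$.

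For kind 3, the bit $v'_\omega$ is unknown exactly when $(1-\xi^v_\omega)(1-\xi^s_\omega\xi^u_\omega)=1$. On the probed pair $\kappa_2=0$, since $f_{12}$ and $f_{23}$ have disjoint supports. So $\xi^v_\omega$ and $\xi^v_{\omega'}$ are independent, and the covariance is $\gamma_3\lambda\kappa_1$.

It follows that $H_\beta(e|O_1,S_1)$ equals
\[
\alpha_1-\gamma_1\lambda\kappa_1,\qquad\alpha_2-\gamma_2\lambda\kappa_2,\qquad\alpha_3-\gamma_3\lambda\kappa_1
\]
for the three kinds, where the rational constants $\alpha_j$ depend only on $\theta$. Let $\alpha(t)$ be the sum of $w_e\alpha_{\mathrm{kind}(e)}$ over the probes of one channel use of type $t$. Choose
\[
c(t)=c_0-\alpha(t)+\tfrac\lambda2q(t),
\]
with an integer $c_0$ large enough that every $c(t)$ is nonnegative. By (\ref{energy}),
\begin{equation}\label{cost}
\sum_ew_eH_\beta(e|O_1,S_1)+\sum_ic(t_i)=nc_0+\tfrac\lambda2\cE(\beta).
\end{equation}
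Define the threshold $\varphi_\eta=mL(h^*)-\eta c_0$.

\subsection{Analysis When $\mathsf M$ Halts}

Take a layout of energy $0$, and let $U_1,U_2$ be independent and uniform on $\cU_\beta$. Then $\Phi_0=2N$, and $U_+$ is independent of $U_1$. By subadditivity and (\ref{cost}), $H(O_2|O_1,S)\le\eta nc_0$. With (\ref{ideal1}), this gives
\begin{equation}\label{yes}
\sup\Phi/n\ge\varphi_\eta\qquad\text{for every admissible }\eta .
\end{equation}

\subsection{Analysis When $\mathsf M$ Does Not Halt}

We claim that
\begin{equation}\label{no}
\sup\Phi/n<\varphi_\eta\qquad\text{for all sufficiently small }\eta .
\end{equation}
Suppose not. Then along a sequence $\eta\to0$, there are block lengths, types, and inputs with $\Phi\ge n(\varphi_\eta-\eta^2)$. Below, $o(N)$ denotes $N$ times a quantity that tends to zero along this sequence. We do not need $n\to\infty$.

\subsubsection{The entropies are nearly determined}
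For $\Lambda\subseteq\{u,v,u',v',s\}$, let $h(\Lambda)$ be the joint entropy of the vectors in $\Lambda$ given $U_+$, divided by $N$. Then $h\in\mathcal H$.

We use Shearer's inequality in the following form. Let $\mathcal I$ be an independent random set that contains each index with probability $p$, with arbitrary correlations. Since $H(x_{\mathcal I}|J)\ge\sum_{i\in\mathcal I}H(x_i|x_{<i},J)$ for every fixed $\mathcal I$,
\begin{equation}\label{shearer}
\Ex\,H(x_{\mathcal I},J)\ge p\,H(x,J)+(1-p)H(J).
\end{equation}
Applying (\ref{shearer}) to the seven rules in turn gives $H(O_1|U_+,S_1)\ge N\,\Ex\,h(\Lambda)$. Lemmas~\ref{l:tie} and~\ref{l:lp} now yield
\begin{equation}\label{chain}
\Phi\le\Phi_0-H(O_1|U_+,S_1)\le I(a_1;b_1|U_+)-H(O_1|U_+,S_1)\le NL(h)\le NL(h^*).
\end{equation}
Since $\Phi\ge NL(h^*)-o(N)$, each inequality is tight up to $o(N)$. Compactness of $\mathcal H$ and uniqueness of the maximizer imply $h\to h^*$. Consequently, $\Phi_0=2N-o(N)$.

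We may apply (\ref{shearer}) to the rules $(u,2\theta)$ and $(u',2\theta)$ last. The term in which none of the other five rules inserts its symbol has a fixed positive weight, so that term is also tight up to $o(N)$. With $p=2\theta$ and $\mathcal I,\mathcal I'$ as in Lemma~\ref{l:perm}, this says
\begin{equation}\label{tight}
\Ex\,H(u_{\mathcal I},u'_{\mathcal I'}|U_+)\le(2p-p^2)N+o(N).
\end{equation}
The same holds for $v,v'$ with $p=\theta$.

\subsubsection{The inputs are nearly linear}
Both $H(a_1)$ and $H(b_2)$ are at most $\min\{2N,H(U_+)\}$. So $\Phi_0=2N-o(N)$ forces $H(a_1),H(b_2)\ge2N-o(N)$ and $H(U_+)\le2N+o(N)$. It follows that $H(U_1)$, $H(U_2)$, $H(U_+)$, and $H(U_1|U_+)$ all equal $2N+o(N)$. In particular, $d[U_1;U_2]=o(N)$.

Let $\cU$ be given by Fact~\ref{f:pfr}. Since
\[
H(U_1+U^\circ)=H(U_1\bmod\cU)+\dim\cU\ge\max\{H(U_1),\dim\cU\},
\]
the bound $d[U_1;U^\circ]=o(N)$ gives $\dim\cU=2N+o(N)$ and $H(U_1\bmod\cU)=o(N)$.

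We use the following observation twice. Suppose that a subspace $\mathcal V$ and a variable $J$ satisfy $H(U_1\bmod\mathcal V|J)=o(N)$ and $H(U_1|J)\ge\dim\mathcal V-o(N)$. Then, uniformly over linear maps $\Psi$,
\begin{equation}\label{transfer}
H(\Psi U_1|J)=\dim\Psi(\mathcal V)+o(N).
\end{equation}
The upper bound follows by conditioning on the coset. The lower bound follows from $H(U_1|\Psi U_1,J)\le\dim(\mathcal V\cap\ker\Psi)+o(N)$.

\subsubsection{The inputs nearly follow a layout}
Apply (\ref{transfer}) with $\mathcal V=\cU$ and $J=U_+$. By $h\to h^*$ and (\ref{tight}), the coordinate functionals $u,u'$ restricted to $\cU$ satisfy the hypotheses of Lemma~\ref{l:perm} with $\varepsilon\to0$. So do $v,v'$.

The lemma gives permutations $\beta_1,\beta_2$, which together with the given types form a layout $\beta$. The equations defining $\cU_\beta$ have rank $o(N)$ on $\cU$. Using (\ref{transfer}) again,
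\[
H(U_1\bmod\cU_\beta\,|\,U_+)=o(N).
\]

\subsubsection{The probes measure the energy}
Put $J=(U_+,\,U_1\bmod\cU_\beta,\,O_2,\,S_2)$. Since $H(O_2|S_2)=O(\eta N)$, we have $H(U_1|J)\ge2N-o(N)$. Hence (\ref{transfer}) holds for $\mathcal V=\cU_\beta$ and this $J$. Note that $S_1$ is independent of $(U_1,J)$.

Each component belongs to $O(1)$ probes. We can therefore split the probes into $O(1)$ families, each consisting of probes of equal weight on disjoint pairs of components. For each such family $\mathcal F$,
\begin{align}\label{family}
\sum_{e\in\mathcal F}H(e|O_1,S_1,J)&\ge H(\mathcal F,O_1|S_1,J)-H(O_1|S_1,J)\nonumber\\
&=H_\beta(\mathcal F|O_1,S_1)+o(N)=\sum_{e\in\mathcal F}H_\beta(e|O_1,S_1)+o(N).
\end{align}
The last equality uses the independence of the components under $H_\beta$.

Now expand $H(O_2|O_1,U_+,S)$ by the chain rule. The coin of probe $e$ is independent of everything preceding it. Its term is therefore $\eta w_e$ times the entropy of its value given $O_1,U_+,S_1$ and the earlier coins and outcomes. This conditioning is a function of $(O_1,S_1,J)$. The fresh bits contribute exactly $\eta\sum_ic(t_i)$. By (\ref{family}) and (\ref{cost}),
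\[
H(O_2|O_1,U_+,S)\ge\eta\big(nc_0+\tfrac\lambda2\cE(\beta)-o(N)\big).
\]
Combining this with (\ref{chain}) gives
\[
n(\varphi_\eta-\eta^2)\le\Phi\le n\varphi_\eta-\eta\big(\tfrac\lambda2\cE(\beta)-o(N)\big).
\]
Thus $\cE(\beta)/n\le o(1)$, contradicting Lemma~\ref{l:layout}. This proves (\ref{no}).

\subsection{Proof of Theorem~\ref{th:main}}

Additional users may be given one-element alphabets, so take $K=2$. Consider the MAC-WT channel associated with $\mathsf T_\eta^k$. It has rational transition probabilities and is computable from $(\mathsf M,\eta,k)$. Lemma~\ref{l:embed} and Theorem~\ref{th:cap} give
\begin{equation}\label{sandwich}
\log|\F|+k\,\Theta(\mathsf T_\eta)\le\Chlp\le\Csum\le\log|\F|+k\,\Theta(\mathsf T_\eta)+2 .
\end{equation}

Suppose that $\Csum$ or $\Chlp$ has a $\Delta$-tight computable converse. Given $\mathsf M$, accept at once if there is no vertex type. Otherwise, run the converse in parallel over all admissible $\eta$ and all $k$. Accept as soon as a printed bound is verified to be strictly smaller than the computable number
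\[
\log|\F|+k(\varphi_\eta-\sigma_\eta).
\]

If $\mathsf M$ halts, (\ref{ThetaPhi}), (\ref{yes}), and (\ref{sandwich}) show that this never happens. If $\mathsf M$ does not halt, (\ref{no}) gives an $\eta$ with $\Theta(\mathsf T_\eta)<\varphi_\eta-\sigma_\eta$. Once $k$ times this gap exceeds $\Delta+2$, the procedure accepts. The non-halting machines would then be recursively enumerable, which is false.

Finally, adding $\Delta$ to a $\Delta$-approximation gives a $2\Delta$-tight converse. This proves the second assertion. \hfill$\Box$

\section{Two-User Binary Vector Adder Channel}\label{s:ex}

We now prove Theorem~\ref{th:ex}. The example shows the benefit of permuting coordinates in its simplest form, and it uses neither Fact~\ref{f:al} nor Fact~\ref{f:pfr}.

Let $T_j=U_j=(a_j,b_j)\in\F_2^k\times\F_2^k$, and let $S$ be a fair bit drawn by the channel. Put $O=a_1$ if $S=0$ and $O=b_1$ if $S=1$. Define
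\[
E=(a_1,b_2),\qquad D=(U_1+U_2,\,S,\,O),
\]
and take the associated channel (\ref{assoc}).

For one channel use, Lemma~\ref{l:tie} gives
\[
H(E)-H(D)\le I(a_1;b_1|U_+)-1-\tfrac12H(a_1|U_+)-\tfrac12H(b_1|U_+)\le-1 .
\]
By Lemma~\ref{l:embed}, $C_1\le\log|\F|+1$.

For two channel uses, let each user draw its own independent uniform $x,x'\in\F_2^k$ and send $(x,x')$ followed by $(x',x)$. Then $H(E^2)=4k$. The two sums have joint entropy $2k$ and are independent of the input of user $1$. With probability $1/2$, the two observations $O$ reveal the same vector. Hence
\[
H(D^2)=2k+2+\tfrac32k,\qquad\Theta_2\ge\tfrac12k-2 .
\]
By Lemma~\ref{l:embed}, $\mathscr R_2$ contains a tuple with
\[
R_1^{\rm s}\ge\log|\F|+k/4-1\ge C_1+k/4-2 .
\]
The improvement is strict for $k\ge9$. \hfill$\Box$

\section{Conclusions}\label{s:con}

The capacity region of the $K$-user DM MAC-WT channel is the limit of block versions of the region in \cite{xwc}. For $K\ge2$, no computable block length suffices, and no computable converse is tight even up to an additive constant. The channels in the uncomputability proof have very large alphabets. The proof does not settle the capacity region for degraded channels, Gaussian channels, or fixed small alphabets, where a formula may still exist.

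\appendices

\section{Proof of Lemma~\ref{l:embed}}\label{a:embed}

We omit the superscript $n$ and multiply sequences coordinatewise.

For the first assertion, draw $T_1,T_2$ from a maximizer of $\Theta_n$. Let $V_1=(W,W')$ be uniform and independent of them, and let $V_2$ be constant. Then
\[
I(V_1;Y)=2n\log|\F|-H(D),\qquad I(V_1;Z)=n\log|\F|-H(E).
\]
Their difference is $n\log|\F|+\Theta_n\ge0$. Apply (\ref{xwc}) with $\cK'=\{1\}$.

For the second assertion we need an aligned image bound in the manner of \cite{davoodi}. If $(W,D)$ has any joint distribution and is independent of $G$, then
\begin{equation}\label{ais}
H(W+GD|G)\ge\max\{H(W),H(D)\}-n .
\end{equation}
Let $A$ be either $W$ or $D$. Write the other as a function of $A$ and an independent random variable, and condition on that variable. Take two values of $A$ that differ in $j$ coordinates. At each of those coordinates, at most one value of $G_i$ makes their images agree. So the images coincide with probability at most $(|\F|-1)^{-j}$. The expected number of values having the same image as a given one is therefore at most $\sum_j\binom nj=2^n$. By Jensen's inequality, the entropy of $A$ given its image and $G$ is at most $n$. This proves (\ref{ais}).

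Now let $V=(V_1,V_2)$ be as in (\ref{Cn}). Using (\ref{ais}) and its conditional form,
\begin{align*}
H(Y|G)&\le n\log|\F|+H(W'),\\
H(Z|G')&\ge H(W')-n,\\
H(Y|V,G)&\ge H(W'|V)+H(D|W',V)-n,\\
H(Z|V,G')&\le H(W'|V)+H(E|W',V).
\end{align*}
Since $G,G'$ are independent of $V$, it follows that
\[
I(V;Y)-I(V;Z)\le n\log|\F|+2n+H(E|W',V)-H(D|W',V).
\]
Given $(W',V)$, the inputs $T_1,T_2$ remain independent. The last difference is therefore at most $\Theta_n$. \hfill$\Box$

\section{Proof of Lemma~\ref{l:lp}}\label{a:lp}

Expand $L(h)=L_0(h)+\theta L_1(h)+\theta^2L_2(h)+O(\theta^3)$. We maximize $(L_0,L_1,L_2)$ lexicographically, writing $I(x;x')=h(x)+h(x')-h(xx')$.

First, $L_0\le2$, with equality exactly when $h(uv)=h(u'v')=h(uvu'v')=2$. On this face, each of $u,v,u',v'$ has value $1$, so $L_1=-6$. Also,
\[
L_2=4I_{11}+2I_{12}+2I_{21}+I_{22},
\]
where $I_{11}=I(u;u')$, $I_{12}=I(u;v')$, $I_{21}=I(v;u')$, and $I_{22}=I(v;v')$.

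On the face, $I(u;v)=I(u';v')=0$. Submodularity then shows that every row and column of the nonnegative matrix $(I_{jk})$ sums to at most $1$. Hence
\[
L_2=I_{11}+(I_{11}+I_{12})+(I_{11}+I_{21})+\sum_{j,k}I_{jk}\le5,
\]
with equality only for the identity matrix. In that case $h(uu')=h(vv')=1$, and the relations defining $\mathcal H$ force $h=h^*$.

Thus $h^*$ is the unique lexicographic maximizer. For each of the finitely many other vertices $h$ of $\mathcal H$, the polynomial $L(h^*)-L(h)$ in $\theta$ has a positive lowest nonzero coefficient. It is therefore positive for all small $\theta$. \hfill$\Box$

\section{Proof of Lemma~\ref{l:perm}}\label{a:perm}

Sample the two lists independently at rates $x$ and $x'$, and let $g(x,x')$ be the expected rank divided by $N$, minus $x+x'-xx'$. By submodularity of rank, $g$ is concave in each variable separately. The hypotheses give $|g|\le\varepsilon$ on the boundary of $[0,1]^2$, so $g\ge-\varepsilon$ everywhere. They also give $g(p,p)\le\varepsilon$.

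A concave function on $[0,1]$ that is bounded below by $-\varepsilon$ and is $O_p(\varepsilon)$ at $p$ is $O_p(\varepsilon)$ everywhere. Applying this in each variable gives $|g|\le\delta$, where $\delta=c_p'\varepsilon$.

Let $\rho(r,r')$ be the expected rank at the rates $x=1-e^{-r}$ and $x'=1-e^{-r'}$. Then
\begin{equation}\label{rho}
\big|\rho(r,r')-N(1-e^{-r-r'})\big|\le\delta N .
\end{equation}
Let $\mathcal P$ be the span of the sampled vectors. Suppose that a coset $\zeta$ of $\mathcal P$ contains $n_\zeta$ entries of $u$ and $n'_\zeta$ entries of $u'$. Increasing $r$ samples each entry of $u$ at rate $1$, so $\partial_r\rho=\Ex\sum_{\zeta\ne0}n_\zeta$. Over $\F_2$, sampling a vector from a nonzero coset absorbs exactly that coset into the span. Hence
\[
\partial_r^2\rho=-\Ex\sum_{\zeta\ne0}n_\zeta^2,\qquad
\partial_r\partial_{r'}\rho=-\Ex\sum_{\zeta\ne0}n_\zeta n'_\zeta,\qquad
\partial_{r'}^2\rho=-\Ex\sum_{\zeta\ne0}(n'_\zeta)^2 .
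\]

Set $\tau=\delta^{1/3}$ and $\psi(z)=\rho(\tau+z,\tau-z)$. By (\ref{rho}), $2\psi(0)-\psi(\tau)-\psi(-\tau)\le4\delta N$. So at some $z\in(-\tau,\tau)$,
\[
\Ex\sum_{\zeta\ne0}(n_\zeta-n'_\zeta)^2=-\psi''(z)\le4\delta N/\tau^2=4\tau N .
\]
At that point $\Ex\dim\mathcal P\le2\tau N$. Some sample therefore satisfies
\[
\dim\mathcal P+\sum_{\zeta\ne0}|n_\zeta-n'_\zeta|\le6\tau N .
\]

Match as many entries of $u$ and $u'$ as possible within each coset, including the zero coset. Since the lists have equal length, at most $\sum_{\zeta\ne0}|n_\zeta-n'_\zeta|$ entries of $u'$ remain unmatched. Complete the matching to a permutation. Every matched sum lies in $\mathcal P$, so the rank in question is at most $6\tau N$. \hfill$\Box$

\section{Proof of Theorem~\ref{th:cap}}\label{a:cap}

A code for the channel from $V_{\cK}$ to $(Y^n,Z^n)$ is a code for the original channel with randomized encoders. Thus (\ref{xwc}) and time sharing give $\mathscr R_n\subseteq\mathscr C$.

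Conversely, take a sequence of codes achieving a given tuple, and set $V_k=(M_k^{\rm s},M_k^{\rm o})$. For $\cS'\subseteq\cS\subseteq\cK$, Fano's inequality and secrecy give
\[
I(V_{\cS};Y^n|V_{\cK\setminus\cS})\ge n(R_{\cS}^{\rm s}+R_{\cS}^{\rm o})-o(n),\qquad
I(V_{\cS'};Z^n)\le nR_{\cS'}^{\rm o}+o(n).
\]
Replace every rate $R$ by $[R-\varepsilon]^+$. In (\ref{xwc}) with $\cK'=\cK$, each left side either becomes zero or decreases by at least $\varepsilon$. The new tuple therefore lies in $\mathscr R_n$ for large $n$. Let $\varepsilon\to0$.

Apply (\ref{xwcsum}) to the block channel. Taking $\cK'=\cK$ shows that the largest sum secrecy rate in $\mathscr R_n$ is at least $C_n$. For any other $\cK'$, freezing $V_{\cK\setminus\cK'}$ at its best value shows that the rate is at most $C_n$.

Finally, apply the support lemma \cite[Appendix~C]{egk} to one user at a time, preserving the distribution of $X_k^n$ and the value of $H(Z^n|V_{\cK})-H(Y^n|V_{\cK})$. This restricts $V_k$ in (\ref{Cn}) to at most $|\mathcal X_k|^n+1$ values. So $C_n$ is the maximum of a computable continuous function on a product of simplices, and is computable. \hfill$\Box$

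\section{Proof of Lemma~\ref{l:layout}}\label{a:layout}

\subsection{A Perfect Action Gives Zero Energy}

Take an action on $[n]$ with only good points, and let the generator $(w,i)$ act as $w$. The graph of these permutations has degree at most $2|\mathcal G|$. Color the points so that distinct neighbors have different colors. For cell $x$, let the vertex type record the colors at and around $x$, and let the edge type record the colors of the edges with tail $x$. Both conditions on vertex types hold.

Regard $(x,\ell)\in\Omega$ as the end $\ell$ in the copy of its triangle whose corner $0$ is at $x$. On side $1$, assign it to the point at which it lies. On side $2$, assign it to the tail of its edge. Keep the label $\ell$ on both sides. For each fixed $\ell$ these maps are bijections of $[n]$, so they define a layout.

By construction, $f_{kl}^{(k)}=f_{kl}^{(l)}$ for all three weights, and the three supports are disjoint. Substituting in (\ref{energy}) gives $\cE=0$.

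\subsection{Small Energy Gives Few Defects}

For any layout, (\ref{energy}) can be rewritten as
\[
\cE=\|\kappa_1-f_{12}^{(2)}-f_{13}^{(3)}\|^2+\mu\|\kappa_2-f_{23}^{(3)}\|^2-2\langle f_{12}^{(2)},f_{13}^{(3)}\rangle .
\]
Let $n_1,n_2,n_3$ be the numbers of pairs contributing to these three terms. Call such pairs \emph{defects}.

A pair counted by $n_3$ has equal generators on side $2$ and different generators on side $3$. So one of its elements $\omega$ has different generators on these two sides. The unique pair containing $\omega$ with $f_{23}^{(3)}\ne0$ is then counted by $n_2$. Each element lies in exactly one pair with $f_{13}^{(3)}\ne0$, so $n_3\le2n_2$. Therefore
\[
\cE\ge n_1+\mu n_2-2\nu^2n_3\ge n_1+3n_2\ge n_1+n_2+n_3 .
\]
On every pair that is not a defect, the choice of distinct weight values gives
\begin{equation}\label{agree}
f_{12}^{(1)}=f_{12}^{(2)},\qquad f_{13}^{(1)}=f_{13}^{(3)},\qquad f_{23}^{(2)}=f_{23}^{(3)} .
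\end{equation}

\subsection{Few Defects Give a Nearly Perfect Action}

Each step below inspects a bounded neighborhood in a graph of bounded degree, namely the graph of pairs that share a cell on some side. Each conclusion therefore holds with $O(\cE)$ exceptions.

\emph{Labels agree.} An element $\omega$ has two $f_{12}^{(1)}$-neighbors with distinct labels, because its generator occurs in at least three triangles. By (\ref{agree}), both unordered label pairs are the same on sides $1$ and $2$. Intersecting them shows that $\omega$ has the same label $\ell$ on these sides. By the other two identities, its label on side $3$ belongs both to the corner pair of $\ell$ and to the edge pair of $\ell$. So that label is also $\ell$.

\emph{Cells define permutations.} Fix a generator $g$ and a side-$1$ cell $x$. Its tail elements with generator $g$ are pairwise joined by $f_{12}^{(1)}$, so they lie in one side-$2$ cell $i$. The head elements of $i$ with generator $g$ likewise lie in one side-$1$ cell $x'$. This construction is reversible, so $x\mapsto x'$ is a partial injection. Complete it to a permutation $\pi_g$ of $[n]$.

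If $g$ is a loop in the vertex type of $x$, then $f_{12}^{(1)}$ also joins its tail and head elements, and so $x'=x$. Otherwise the two colors in $\chi$ differ. The weights carry $\chi$ from $x$ to $i$ and then to $x'$, so $x$ and $x'$ have different colors. Thus $\pi_g$ fixes $x$ exactly when $g$ is a loop at $x$.

\emph{Triangles close.} Fix a triangle with generators $g_1,g_2,g_3$ on the edges $0\to1$, $1\to2$, $0\to2$. Its two corner-$0$ elements in the side-$1$ cell $x$ lie in one side-$3$ cell. In that cell, each of the three corner pairs of the triangle lies in one side-$1$ cell, and each of its three edge pairs lies in one side-$2$ cell. Hence $x\pi_{g_1}\pi_{g_2}=x\pi_{g_3}$.

\emph{The permutations come from an action.} Write $\approx$ for agreement outside $O(\cE)$ points. For distinct $i,j,k$ we have $\pi_{(1,i)}\pi_{(1,j)}\approx\pi_{(1,k)}$. Since there are four indices, the four permutations $\pi_{(1,k)}$ approximately agree. By cancellation, they approximately equal the identity. The relations $\pi_{(w,i)}\pi_{(1,j)}\approx\pi_{(w,k)}$ then give $\pi_{(w,i)}\approx\pi_{(w,k)}$. Therefore
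\[
\pi_{(w,1)}\pi_{(w',1)}\approx\pi_{(ww',1)}\qquad\text{whenever }w,w',ww'\in\mathcal B .
\]

Let each $\gamma\in\Gamma$ act by $\pi_{(\gamma,1)}$. By induction on word length, each $w\in\mathcal B$ acts approximately as $\pi_{(w,1)}$. The second condition on vertex types now shows that all but $O(\cE)$ points are good. If $\mathsf M$ does not halt, Fact~\ref{f:al} gives $\cE\ge\delta'n$ for some $\delta'>0$. \hfill$\Box$

\end{document}
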